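\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\prg}{\ensuremath{\mathsf{PRG}}}
\newcommand{\tvar}{\mathsf{Tvar}}
\newcommand{\tdev}{\mathsf{Tdev}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{definition}{Definition}

\title{Fooling Fourier shapes by iterated hashing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, self-contained proof of the theorem of Gopalan, Kane and Meka
that \emph{Fourier shapes}, products of $n$ functions from $[m]$ to the complex
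unit disk, have an explicit pseudorandom generator with nearly logarithmic
seed-length. Our generator repeats one hashing step, which shrinks the alphabet
and the dimension together. Its only ingredient is $k$-wise independence, and
its analysis rests on the inequalities of Cauchy--Schwarz and Markov. The proof
also gives a shorter seed: for error $\eps$ we use
$O(\log(mn)+\log(1/\eps)\log\log(1/\eps))$ bits, in place of
$O(\log(mn/\eps)(\log\log(mn/\eps))^2)$.
\end{abstract}

\section{Introduction}

How many random bits are needed to imitate a long random string, when the
observer has little memory? Nisan's pseudorandom generator (\prg) \cite{Nis92}
fools every logspace test that reads $n$ bits once, in order, to error $\eps$
with a seed of $O(\log^2(n/\eps))$ bits. A random function would need only
$O(\log(n/\eps))$. Much work has gone into closing this gap for natural
families of tests, and the case of polynomially small error has been
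especially stubborn. Gopalan, Kane and Meka \cite{GKM15} nearly closed it for
several families at once, by fooling a single class of complex-valued
functions. This paper gives an elementary proof of their theorem.

\subsection{Fourier shapes}

Write $\C_1$ for the closed unit disk in $\C$.

\begin{definition}[\cite{GKM15}]
A function $f:[m]^n\to\C_1$ is an \emph{$(m,n)$-Fourier shape} if it factors as
$f(x)=\prod_{i=1}^n f_i(x_i)$ with $f_i:[m]\to\C_1$. Its \emph{alphabet size}
is $m$ and its \emph{dimension} is $n$.
\end{definition}

\begin{definition}
A map $\calG:\zo^r\to[m]^n$ \emph{fools} $f$ with error $\eps$ if
$|\E_z[f(\calG(z))]-\E[f]|<\eps$, where $z$ is uniform and $\E[f]$ is the
average of $f$ over $[m]^n$. We call $r$ the \emph{seed-length}, and call
$\calG$ \emph{explicit} if it is computable in time $\poly(n,\log(m/\eps))$.
\end{definition}

The motivating example is the exponential $\exp(2\pi\mathrm{i}\alpha L(x))$ of
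a linear form $L$. By Fourier inversion, a \prg{} for these functions also
fools halfspaces, modular tests and combinatorial shapes.

\subsection{Our results}

We prove the following.

\begin{thm}\label{thm:main}
For all $m,n\ge1$ and $0<\eps\le1/4$, an explicit generator
$\calG:\zo^r\to[m]^n$ fools every $(m,n)$-Fourier shape with error $\eps$,
where
\[ r=O\bigl(\log(mn)+\log(1/\eps)\log\log(1/\eps)\bigr). \]
\end{thm}

This contains the main theorem of \cite{GKM15}, which has
$r=O(\log(mn/\eps)(\log\log(mn/\eps))^2)$. The reductions of that paper carry
the saving over to Boolean tests.

\begin{cor}\label{cor:apps}
Let $\lambda(x)=\log x\cdot\log\log x$ and $0<\eps\le 1/4$. There are explicit
generators with error $\eps$ and seed-length
\begin{enumerate}
\item $O(\lambda(n/\eps))$ for halfspaces over $\zo^n$;
\item $O(\log n+\lambda(M/\eps))$ for linear tests over $\zo^n$ with any
modulus up to $M$;
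\item $O(\log m+\lambda(n/\eps))$ for combinatorial shapes over $[m]^n$.
\end{enumerate}
\end{cor}

The proof in \cite{GKM15} has four components. The first is an inequality for
products of $k$-wise independent complex variables of small total variance,
proved by complex logarithms, truncation and inclusion-exclusion. The second
is a separate generator for high variance, built from subsampling, small-bias
hashing and the small-space generators of \cite{NZ96,INW94}. The other two are
an alphabet reduction and a dimension reduction, which run in nested loops.
We replace all four by one reduction, run in one loop. We need neither the
product inequality, nor small-space generators, nor load-balancing estimates.
The whole proof is in Sections \ref{sec:prelims}--\ref{sec:together}, and the
only fact it quotes is the standard construction of $k$-wise independent
functions.

\subsection{Other related work}

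The closest work is \cite{GKM15}, from which we keep the overall plan:
distinguish low from high variance, hash coordinates into buckets, and view
what remains as a smaller Fourier shape. Increasing the independence as the
problem shrinks is an idea of \cite{KMN11,CRSW13,GMRTV12}. Shrinking the
alphabet by looking symbols up in a table of limited independence is due to
Gopalan et al.\ \cite{GMRTV12}. Gopalan and Yehudayoff \cite{GY14} simplified
its analysis for combinatorial rectangles, reaching seed-length
$O((\log\log n+\log(m/\eps))\log\log(m/\eps))$.

Three further ideas are borrowed. Forbes and Kelley \cite{FK18} expand a
product only until $k$ nonconstant factors have appeared, and bound the
resulting terms by a second moment under $2k$-wise independence. Lemmas
\ref{lem:average} and \ref{lem:low} follow this pattern. The coordinate that
we resample in each bucket acts like the noise of Haramaty, Lee and Viola
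\cite{HLV18}. The tail bound in Lemma \ref{lem:high} uses the symmetric
polynomial method of Schmidt, Siegel and Srinivasan \cite{SSS95}. What we add
is the combined reduction, and the observation that it can be analyzed through
the sum of the standard deviations.

Kothari and Meka \cite{KM15} obtained seed-length
$O(\log n+\log(1/\eps)\log\log(1/\eps))$ for spherical caps. Lee \cite{Lee19}
gave near-optimal generators for products of Boolean functions whose input bits
come in an unknown order. The recursion of \cite{INW94} has a very short
analysis on Fourier shapes (see \cite[Section I.1]{Mei26} for a version), but
that analysis pays about $\log(n/\eps)$ bits at each of $\log n$ levels. A
recent preprint \cite{OAI26} announces $\mathsf{L}=\mathsf{BPL}$. That
statement does not by itself supply a generator, and we make no use of it. The
bound of \cite{GKM15} is still the one invoked in current applications
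\cite{WZ26}, and we know of no earlier improvement for general Fourier shapes.

\section{Proof overview}

Let $\sigma_i$ be the standard deviation of $f_i$ on a uniform input. Think of
$m=\poly(n)$, $w=n^{1/8}$ and $t=n^{7/8}$. We hash the coordinates into about
$t$ buckets of size at most $w$, and fix a $2k$-wise independent table
$g:[n]\times[t^2]\to[m]$. Each bucket draws an \emph{address} $u\in[t^2]$, and
its members $i$ output $g(i,u)$. As a function of the buckets' choices, $f$ is
again a Fourier shape, with about $t$ coordinates and an alphabet of size
$\poly(t)$. So we can recurse, provided that this step nearly preserves
$\E[f]$.

\subsection{Low-deviation Fourier shapes}

Expand each $f_i$ around its mean. Nonconstant terms of degree below $k$ have
expectation zero, and the remaining terms can be grouped into one term for each
set $T$ of $k$ coordinates, of size $\prod_{i\in T}\sigma_i$. All but one of
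the members of $T$ then earn a factor of roughly $1/t$. A member that is the
first in its bucket earns it from the square-root cancellation in an average
over $t^2$ addresses. Any other member has collided with an earlier one, which
happens with probability about $1/t$. The triangle inequality now bounds the
error by $t(\sum_i\sigma_i/t)^k$, which is small when $\sum_i\sigma_i\le t/w$.

\subsection{High-variance Fourier shapes}

Otherwise Cauchy--Schwarz gives $\sum_i\sigma_i^2\ge t/w^3=\sqrt n$. This is
where it pays to take $t$ much larger than $\sqrt n$. The true expectation is
now tiny, and we only have to keep it tiny. To do so, we let each bucket pick
one member at random and give it a fresh address. This exposes a $1/w$ fraction
of the total variance, which is far more than we need. No generator for an
intermediate range of variances is required.

\section{Preliminaries}\label{sec:prelims}

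Logarithms are in base $2$. For a Fourier shape $f=\prod_i f_i$ and a uniform
$U\in[m]$, set
\[ \mu_i=\E[f_i(U)],\qquad \sigma_i^2=\E|f_i(U)-\mu_i|^2,\qquad
   \sigma_T=\prod_{i\in T}\sigma_i\quad(T\subseteq[n]). \]
The \emph{total variance} of $f$ is $\tvar(f)=\sum_i\sigma_i^2$, and its
\emph{total deviation} is $\tdev(f)=\sum_i\sigma_i$. Since
$\sigma_i^2\le1-|\mu_i|^2\le2(1-|\mu_i|)$, we have $\sigma_i\le1$ and
\begin{equation}\label{eq:mean}
1-|\mu_i|\ge\sigma_i^2/2,\qquad\text{whence}\qquad
|\E[f]|=\prod_i|\mu_i|\le e^{-\tvar(f)/2}.
\end{equation}

A random function is \emph{$k$-wise independent} if its values at any $k$ or
fewer distinct points are independent and uniform. Random polynomials of degree
less than $k$ over a field of characteristic two give the following (see
\cite[Corollary 3.34]{Vad12}).

\begin{fact}\label{fact:hash}
If $M$ is a power of two, then a $k$-wise independent function $[N]\to[M]$ can
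be sampled with $O(k\log(NM))$ random bits and evaluated in time
$\poly(k,\log(NM))$.
\end{fact}

\section{Reducing the alphabet and the dimension together}\label{sec:reduce}

This section constructs the step that our generator repeats.

\begin{thm}\label{thm:reduce}
Let $k\ge1$ be an integer, and let $m,w,t$ be powers of two with $w\ge4$ and
$t\ge kw^6$. Let $n\le wt$, and put $m'=t^4w$ and $n'=\min(n,2t)$. There is a
random map $R:[m']^{n'}\to[m]^n$, sampled with $O(k\log(mt))$ bits and
computable in time $\poly(n,k,\log(mt))$, such that for every $(m,n)$-Fourier
shape $f$:
\begin{enumerate}
\item $f\circ R$ is an $(m',n')$-Fourier shape for every outcome of $R$;
\item $\bigl|\E_R\E[f\circ R]-\E[f]\bigr|\le t\,w^{-k}$.
\end{enumerate}
\end{thm}

The map $R$ is determined by two independent random functions $h$ and $g$.
\begin{itemize}
\item \textbf{Buckets.} Let $h:[n]\to[t]$ be $k$-wise independent. Cut each
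class $h^{-1}(c)$, in increasing order, into $\lceil|h^{-1}(c)|/w\rceil$
nonempty pieces of size at most $w$. There are at most $n/w+t\le2t$ pieces, and
also at most $n$. List them as the \emph{buckets} $B_1,\dots,B_{n'}$, adding
empty buckets if necessary.
\item \textbf{Table.} Let $g:[n]\times[t^2]\to[m]$ be $2k$-wise independent.
\item \textbf{Output.} Read each input symbol $Y_j\in[m']$ as a triple
$(u_j,v_j,p_j)\in[t^2]\times[t^2]\times[w]$. The \emph{address} of $i\in B_j$
is
\[ A_i=\begin{cases} v_j&\text{if $i$ is the $p_j$-th element of $B_j$,}\\
                     u_j&\text{otherwise.}\end{cases} \]
The output $X=R(Y)$ is given by $X_i=g(i,A_i)$.
\end{itemize}

From now on $Y$ is uniform and independent of $g$ and $h$, so that
$\E_R\E[f\circ R]=\E[f(X)]$. For fixed $h$, every address is uniform in
$[t^2]$, and addresses from different buckets are independent. Fix $f$, and
write
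\[ Z_i(a)=f_i(g(i,a))-\mu_i\qquad(i\in[n],\ a\in[t^2]). \]

\subsection{Averaging over addresses}

Both halves of the analysis use the same second-moment estimate.

\begin{lem}\label{lem:average}
Let $T\subseteq[n]$ have size $k$. Let $a\in[t^2]^T$ be a random vector,
independent of $g$, that takes each value with probability at most $t^{-2q}$.
Then
\[ \E_g\Bigl|\E_a\prod_{i\in T}Z_i(a_i)\Bigr|\le t^{-q}\sigma_T. \]
\end{lem}

\begin{proof}
Let $a'$ be an independent copy of $a$. For fixed $a$ and $a'$, the product
$\prod_{i\in T}Z_i(a_i)\overline{Z_i(a'_i)}$ reads at most $2k$ entries of $g$,
so its expectation over $g$ factors over $i$. The $i$-th factor is $\sigma_i^2$
if $a_i=a_i'$, and $0$ otherwise. Hence
\[ \E_g\Bigl|\E_a\prod_{i\in T}Z_i(a_i)\Bigr|^2
   =\sigma_T^2\Pr[a=a']\le t^{-2q}\sigma_T^2, \]
and Cauchy--Schwarz finishes the proof.
\end{proof}

\subsection{Fooling low-deviation Fourier shapes}

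\begin{lem}\label{lem:low}
$\bigl|\E[f(X)]-\E[f]\bigr|\le t\,(\tdev(f)/t)^k$.
\end{lem}

\begin{proof}
Fix $h$, and order the coordinates so that those in $B_1$ come first, then
those in $B_2$, and so on. Write $Z_S=\prod_{i\in S}Z_i(A_i)$. Multiply out
$f(X)=\prod_i(\mu_i+Z_i(A_i))$, and group the terms with $|S|\ge k$ according
to the set $T$ of the first $k$ elements of $S$. This gives
\begin{equation}\label{eq:expand}
f(X)=\sum_{|S|<k}Z_S\prod_{i\notin S}\mu_i+\sum_{|T|=k}Z_TW_T,
\qquad
W_T=\prod_{\substack{i<\max T\\ i\notin T}}\mu_i\prod_{i>\max T}f_i(X_i).
\end{equation}
For each fixed $Y$ we have $\E_g[Z_S]=0$ when $0<|S|<k$. So the first sum has
expectation $\prod_i\mu_i=\E[f]$.

Now consider a set $T$ in the second sum. Say it meets $q$ buckets, of which
$B_j$ is the last. Since $h$ is constant on each bucket, $q\ge|h(T)|$.
Condition on $Y_j,\dots,Y_{n'}$. Then $W_T$ depends on $g$ alone, and
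$|W_T|\le1$. The vector $(A_i)_{i\in T}$ still contains $q-1$ independent
uniform addresses, one from each earlier bucket that meets $T$. So it takes
each value with probability at most $t^{-2(q-1)}$. By Lemma \ref{lem:average},
\[ \Bigl|\E_{g,Y_1,\dots,Y_{j-1}}[Z_TW_T]\Bigr|
   \le\E_g\Bigl|\E_{Y_1,\dots,Y_{j-1}}[Z_T]\Bigr|
   \le t^{1-q}\sigma_T\le t^{1-|h(T)|}\sigma_T. \]
Remove the conditioning, sum over $T$, and average over $h$ to get
\begin{equation}\label{eq:low}
\bigl|\E[f(X)]-\E[f]\bigr|
   \le t\sum_{|T|=k}\sigma_T\,\E_h\bigl[t^{-|h(T)|}\bigr].
\end{equation}

The $k$ values of $h$ on $T$ are independent and uniform. Reveal them one at a
time. The $r$-th value contributes a factor $1$ to $t^{-|h(T)|}$ if it repeats
an earlier value, which has conditional probability at most $(r-1)/t$, and
contributes a factor $1/t$ otherwise. This factor therefore has conditional
expectation at most $r/t$, and so $\E_h[t^{-|h(T)|}]\le k!/t^k$. Substitute
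this into \eqref{eq:low} and use $k!\sum_{|T|=k}\sigma_T\le\tdev(f)^k$.
\end{proof}

\subsection{Fooling high-variance Fourier shapes}

\begin{lem}\label{lem:high}
If $\tvar(f)\ge4kw^2$, then $|\E[f(X)]|\le2w^{-k}$.
\end{lem}

\begin{proof}
Fix $h$. Let $\nu_i$ be the average of $f_i(g(i,a))$ over $a\in[t^2]$, let
$\Delta_i=|\nu_i-\mu_i|\le2$, and let $\Delta=\sum_i\Delta_i$. These depend
only on $g$.

Fix $g$ for the moment. Given that $p_j$ points to $i\in B_j$, the factor
$f_i(X_i)=f_i(g(i,v_j))$ has mean $\nu_i$ and is independent of the other
factors of the bucket. So the product over $B_j$ has conditional mean at most
$|\nu_i|$ in absolute value. Each $i\in B_j$ is pointed to with probability
$1/w$, and thus
\[ \Bigl|\E_{Y_j}\prod_{i\in B_j}f_i(X_i)\Bigr|
   \le1-\frac1w\sum_{i\in B_j}(1-|\nu_i|). \]
By \eqref{eq:mean} we have $1-|\nu_i|\ge\sigma_i^2/2-\Delta_i$. Multiplying
over the buckets and using $1-x\le e^{-x}$,
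\begin{equation}\label{eq:high}
\bigl|\E_Y[f(X)]\bigr|\le\exp\Bigl(-\frac{\tvar(f)/2-\Delta}{w}\Bigr).
\end{equation}

It remains to show that $\Delta$ is rarely large. Lemma \ref{lem:average}, with
$a$ uniform and $q=k$, gives $\E_g\prod_{i\in T}\Delta_i\le t^{-k}$ whenever
$|T|=k$. Let $Q$ be the sum of $\Delta_{i_1}\cdots\Delta_{i_k}$ over ordered
$k$-tuples of distinct indices. Then $\E_g[Q]\le(n/t)^k\le w^k$. Suppose that
$\Delta\ge w^2+2k$, and evaluate $Q$ by summing out one index at a time. Each
of these sums omits fewer than $k$ of the $\Delta_i$, so it is at least
$\Delta-2k\ge w^2$. Hence $Q\ge w^{2k}$. By Markov's inequality,
\[ \Pr_g[\Delta\ge w^2+2k]\le w^{-k}. \]
Outside this event, $\tvar(f)/2-\Delta\ge2kw^2-w^2-2k\ge kw^2/2$, so the right
side of \eqref{eq:high} is at most $e^{-kw/2}\le w^{-k}$. The lemma follows,
since $|f|\le1$.
\end{proof}

The two lemmas together cover every Fourier shape.

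\begin{proof}[Proof of Theorem \ref{thm:reduce}]
The bounds on randomness and time come from Fact \ref{fact:hash}, as
$n\le t^2$. For fixed $g$ and $h$, the product $\prod_{i\in B_j}f_i(X_i)$ is a
$\C_1$-valued function of $Y_j$ alone, which proves the first claim.

If $\tdev(f)\le t/w$, the second claim follows from Lemma \ref{lem:low}.
Otherwise, by Cauchy--Schwarz,
\[ \tvar(f)\ge\frac{\tdev(f)^2}{n}\ge\frac{t}{w^3}\ge kw^3\ge4kw^2. \]
Then $|\E[f(X)]|\le2w^{-k}$ by Lemma \ref{lem:high}, and
$|\E[f]|\le e^{-2kw^2}\le w^{-k}$ by \eqref{eq:mean}. The error is at most
$3w^{-k}\le t\,w^{-k}$.
\end{proof}

\section{Putting things together}\label{sec:together}

We apply Theorem \ref{thm:reduce} until the dimension is $O(\log(1/\eps))$, at
which point truly random symbols are affordable. We make no attempt to optimize
constants.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\ell$ be the least power of two with $\ell\ge\log(2/\eps)$. For an integer
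$b\ge1$, put $N_b=\ell\,2^{8b}$. Say that a Fourier shape is \emph{$b$-bounded}
if its dimension is at most $N_b$ and its alphabet size is a power of two that
is at most $N_b^5$.

\paragraph{Rounding the alphabet.}
Let $b_0=\lceil\log(2mn/\eps)\rceil$ and $M=2^{b_0}$, and let $\pi:[M]\to[m]$
be reduction modulo $m$. Under $\pi$, each residue has probability within $1/M$
of $1/m$. So replacing $f_i$ by $f_i\circ\pi$ moves $\mu_i$ by at most $m/M$,
and doing so for all $i$ moves $\E[f]=\prod_i\mu_i$ by at most
$mn/M\le\eps/2$. It therefore suffices to fool $(M,n)$-Fourier shapes with
error $\eps/2$, and to apply $\pi$ to each output symbol. These shapes are
$b_0$-bounded.

\paragraph{One round.}
For $b$-bounded shapes with $b\ge16$, apply Theorem \ref{thm:reduce} with
\[ w=2^b,\qquad t=\ell\,2^{7b},\qquad k=8+\lceil2\ell/b\rceil. \]
Its hypotheses hold because $wt=N_b$ and $k\le\ell w=t/w^6$. The resulting
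shapes have dimension at most $2t$ and alphabet size $t^4w\le t^5$. So they are
$b'$-bounded for $b'=\lceil(7b+1)/8\rceil\le15b/16$. The error of the round is
at most
\[ t\,w^{-k}\le\ell\,2^{7b}\cdot2^{-8b-2\ell}\le2^{-b-\ell}, \]
and the number of random bits it uses is
\[ O\bigl((1+\ell/b)(b+\log\ell)\bigr)=O\bigl(b+\ell+(\ell\log\ell)/b\bigr). \]

\paragraph{The generator.}
Starting from $b_0$, run rounds with parameters $b_0>b_1>\cdots$ until we reach
some $b_d<16$. Let $R_0,\dots,R_{d-1}$ be the maps of these rounds, sampled
independently. Output
\[ (R_0\circ\cdots\circ R_{d-1})(Y), \]
where $Y$ is uniform. As $b_d<16$, the string $Y$ consists of $O(\ell)$ symbols
of $O(\log\ell)$ bits each.

For every fixing of $R_0,\dots,R_{j-1}$, the function
$f\circ R_0\circ\cdots\circ R_{j-1}$ is a $b_j$-bounded Fourier shape. So
composing it with the random map $R_j$ changes its expectation by at most
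$2^{-b_j-\ell}$. The total error is at most
$\sum_{j<d}2^{-b_j-\ell}<2^{-\ell}\le\eps/2$.

The $b_j$ decrease geometrically, so $d=O(\log b_0)$,
$\sum_{j<d}b_j=O(b_0)$ and $\sum_{j<d}1/b_j=O(1)$. Hence the seed-length is
$O(b_0+\ell\log b_0+\ell\log\ell)$. Finally,
\[ \ell\log b_0=\ell\log\ell+\ell\log(b_0/\ell)\le\ell\log\ell+b_0
   \qquad\text{and}\qquad b_0=O(\log(mn)+\ell), \]
so the seed-length is $O(\log(mn)+\ell\log\ell)$, as claimed. No round has
dimension above $n$, so the generator runs in time $\poly(n,\log(m/\eps))$.
\end{proof}

\section{Applications}

For completeness we include the Fourier inversion argument of \cite{GKM15}, in
a finite form. Each test in Corollary \ref{cor:apps} can be written as
$\phi(L(x)\bmod N)$, where $L(x)=\sum_iL_i(x_i)$, each $L_i$ is integer-valued,
and $\phi:\Z_N\to\zo$. A linear test modulo $N$ has this form by definition. A
combinatorial shape is the case where each $L_i$ is $\zo$-valued and $N=n+1$.
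A halfspace over $\zo^n$ can be given integer weights of magnitude
$2^{O(n\log n)}$ \cite{Mur71}, so it has this form with $N=2^{O(n\log n)}$ and
$\phi$ the indicator of a cyclic interval.

\begin{proof}[Proof of Corollary \ref{cor:apps}]
We have
$\phi(L(x)\bmod N)=\sum_{j=0}^{N-1}\hat\phi(j)\exp(2\pi\mathrm{i}jL(x)/N)$, and
each exponential is a Fourier shape. So a generator with error $\delta$ for
Fourier shapes has error at most $\delta\sum_j|\hat\phi(j)|$ on the test. By
Parseval and Cauchy--Schwarz this sum is at most $\sqrt N$, which gives the
second and third items. For an interval, summing a geometric series gives
$|\hat\phi(j)|\le1/(2\min(j,N-j))$ for $j\ne0$. The sum is then
$O(\log N)=O(n\log n)$, which gives the first item.
\end{proof}

\end{document}
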